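# $C^{1,\alpha}$ regularity of $p$-harmonic and fractional $p$-harmonic functions on groups of arbitrary step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $p$-harmonic functions on a Carnot group of any step have Hölder continuous horizontal gradient, for every $1<p<\infty$. We prove the same for the fractional $p$-Laplacian on every homogeneous group, for all $0<s<1$ and $1<p<\infty$. In $\mathbb R^n$ this settles the remaining cases of the fractional $C^{1,\alpha}$ problem. These include the range $p>2/(1-s)$, where solutions were not expected to be Lipschitz.

## 1. Introduction

Let $G$ be a homogeneous group [FS], identified with $\mathbb R^n$ by exponential coordinates. Its dilations are
$$\delta_rx=(r^{d_1}x_1,\dots,r^{d_n}x_n),\qquad 1=d_1=\dots=d_m<d_{m+1}\le\dots\le d_n,$$
and $Q=\sum d_j$. Let $X_j$ and $Y_j$ be the left- and right-invariant fields equal to $\partial_j$ at $0$, and put $\nabla=(X_1,\dots,X_m)$. The group is *Carnot* if $X_1,\dots,X_m$ generate its Lie algebra. The map $x\mapsto\bar x=(x_1,\dots,x_m)$ is a homomorphism onto $\mathbb R^m$. We call the functions $c+\xi\cdot\bar x$ *affine*.

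Fix a symmetric subadditive homogeneous norm $\|\cdot\|$, smooth away from $0$; one always exists [HS]. Balls refer to the metric $d(x,y)=\|x^{-1}y\|$, and $B_r=B_r(0)$. Put
$$J(t)=|t|^{p-2}t,\qquad \Delta_hu(x)=u(xh)-u(x),\qquad d\nu(h)=\|h\|^{-Q-sp}dh .$$

A function $u$, locally bounded in an open set $\Omega$, is *$(s,p)$-harmonic* in $\Omega$ in the following two cases.

* $s=1$, $G$ is Carnot, $\nabla u\in L^p_{\rm loc}(\Omega)$, and $\sum_{j\le m}X_j(|\nabla u|^{p-2}X_ju)=0$ weakly.
* $0<s<1$, $u\in W^{s,p}_{\rm loc}(\Omega)$, $\int_G|u|^{p-1}(1+\|x\|)^{-Q-sp}dx<\infty$, and $\iint J(\Delta_hu)\Delta_h\varphi\,d\nu(h)\,dx=0$ for all $\varphi\in C_c^\infty(\Omega)$.

For the local boundedness of weak solutions see [CDG, DKP, NV].

**Theorem 1.1.** *Let $1<p<\infty$ and $0<s\le1$. There is $\alpha>0$, depending only on $s,p$ and the normed group, such that every $(s,p)$-harmonic function is locally Lipschitz and has locally $\alpha$-Hölder horizontal gradient.*

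*More precisely, suppose $\overline B_{10}\subset\Omega$ and put*
$$\mathcal N=\sup_{B_{10}}|u|+\Big(\int_{G\setminus B_{10}}|u|^{p-1}d\nu\Big)^{1/(p-1)},$$
*omitting the last term if $s=1$. Then for $x,h\in B_1$,*
$$|\nabla u(x)|\le C\mathcal N,\qquad |u(xh)-u(x)-\nabla u(x)\cdot\bar h|\le C\mathcal N\|h\|^{1+\alpha}.\tag{1.1}$$
*If $p(1-s)<2$, in particular if $s=1$, then $C$ depends only on $s,p$ and the normed group. If $p(1-s)\ge2$, we assume in (1.1) that $u$ is not constant in $B_1$, and $C$ also depends on a lower bound for $\mathcal N^{-1}\operatorname{osc}_{B_1}u$.*

The first assertion follows from (1.1) by translating, dilating, and comparing the expansions at two points. The proof uses compactness and gives no explicit $\alpha$ when $p(1-s)<2$.

### Previous results

**The local equation.** Hölder continuity of $u$ is due to Capogna, Danielli and Garofalo [CDG]. Gradient regularity was proved in the Heisenberg group by Zhong [Zho] and Mukherjee–Zhong [MZ], and in step two by Citti–Mukherjee [CM]. In higher step there are results for nondegenerate equations [C] and for $p$ near $2$ [Do]. The general problem is recorded as open in [CM] and, in December 2026, in [G]. Theorem 1.1 solves it for all Carnot groups.

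**The fractional equation in $\mathbb R^n$.** Explicit Hölder exponents and Lipschitz bounds were obtained in [BLS, BDLMS, BT, BS]. Giovagnoli, Jesus and Silvestre [GJS] proved $C^{1,\alpha}$ regularity for $2\le p<2/(1-s)$. Zhang [Zha] proved it for globally bounded solutions when $1<p<2$ and $sp>p-1$. For $p>2/(1-s)$ the known Hölder exponents did not exceed $sp/(p-2)<1$, and [GJS] remarks that solutions were not expected to be Lipschitz. Theorem 1.1 covers all the remaining parameters.

**The fractional equation on groups.** Hölder continuity with a small exponent was proved in the Heisenberg group in [MPPP], and on homogeneous groups, for $sp<Q$, by Novello and Vassilev [NV]. The latter paper was our starting point. We know of no earlier gradient bound for $p\ne2$ on a nonabelian group.

### The method

Horizontal derivatives do not commute with the equation, and in higher step the commutators obstruct the known methods. We never differentiate the equation along the fields $X_j$. The main new ingredient is a Liouville theorem: an entire solution that is Lipschitz *at large scales* depends only on $\bar x$ (Lemma 3.1 and Corollary 3.2). Its proof counts the unit balls on which a central difference of the solution is large, and then descends through the central series. An induction on scales turns this into regularity.

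The compactness framework follows ideas of Savin [Sa] and Serra [Se]. The separation into large and bounded slopes, with estimates uniform in the slope, is also used in [Zha]. Working layer by layer from the center goes back to Capogna [C], and iterating energy estimates for finite differences is in the spirit of [BLS].

Sections 2 and 3 contain the whole proof for $s=1$. Throughout,
$$\sigma=2-p(1-s),\quad p_-=\min(p,2),\quad p_+=\max(p,2),\quad\theta=p_--1,\quad d_*=\min(2,d_{m+1}),$$
with $d_*=2$ if $m=n$. The number $\sigma$ is the order of the equation linearized at a nonconstant affine function.

## 2. Reduction to blow-up limits when $\sigma>0$

For $s<1$, write $L_Ru=f$ if $\frac12\int_G\int_{B_R}J(\Delta_hu)\Delta_h\varphi\,d\nu\,dx=\int f\varphi$ for all test functions $\varphi$.

Let $\mathcal S(A)$ be the following class of functions with $|u|\le A$ in $B_{10}$. If $s=1$, $u$ is a solution in $B_{10}$. If $s<1$, then $u\in W^{s,p}_{\rm loc}(B_{10})$ and $L_1u=f$ in $B_8$, where
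$$|f(x)-f(y)|\le A\big(d(x,y)+|u(x)-u(y)|\big)^\theta\qquad(x,y\in B_8).\tag{2.1}$$
These functions are continuous in $B_7$, by [CDG] or by Lemma 4.1 below.

A solution with $\mathcal N\le1$ belongs to $\mathcal S(A)$ for a universal $A$. Indeed, for $s<1$ take
$$f(x)=\int_{d(x,z)\ge1}J(u(z)-u(x))\,d(x,z)^{-Q-sp}dz.$$
Then (2.1) follows from the local $\theta$-Hölder continuity of $J$, the triangle inequality, and $|B_1(x)\triangle B_1(y)|\le Cd(x,y)$.

**Proposition 2.1.** *Let $\sigma>0$. There is $\alpha_0\in(0,1)$ with the following property. Let $u_i\in\mathcal S(A)$, $x_i\in B_2$, $r_i\to0$, $E_i\ge r_i^{1+\alpha_0}$, and let $\ell_i$ be affine. Put*
$$v_i(y)=\frac{(u_i-\ell_i)(x_i\delta_{r_i}y)}{E_i},\qquad \xi_i=\frac{r_i\nabla\ell_i}{E_i}.$$
*Suppose that $|v_i(y)|\le C(1+\|y\|)^{1+\alpha_0}$ in $B_{4/r_i}$, and that either*

*(a) $|\xi_i|\to\infty$, or*

*(b) $\xi_i=0$ and $\limsup_i\operatorname{osc}_{B_\rho(y)}v_i\le\rho$ for all $y\in G$ and $\rho\ge1$.*

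*Then a subsequence of $v_i$ converges locally uniformly to an affine function.*

This is proved in Sections 3–5. We first deduce the theorem from it.

For $u\in\mathcal S(A)$, let $\ell_{x,r}$ be the $L^2(B_r(x))$-projection of $u$ onto the affine functions. Set
$$\mu(x,r)=\frac1r\operatorname*{osc}_{B_r(x)}u,\qquad\beta(x,r)=\frac1r\sup_{B_r(x)}|u-\ell_{x,r}|,$$
$$e(x,r)=\max\Big\{r^{\alpha_0},\ \sup_{r\le\rho\le4}(r/\rho)^{\alpha_0}\beta(x,\rho)\Big\}.$$
The affine functions form a finite-dimensional space invariant under translations and dilations. Hence, for some $C_0\ge1$,
$$C_0^{-1}\mu(x,r)\le|\nabla\ell_{x,r}|+\beta(x,r)\le C_0\mu(x,r),\tag{2.2}$$
$$r^{-1}\sup_{B_r(x)}|\ell_{x,r}-\ell_{x,\rho}|+|\nabla\ell_{x,r}-\nabla\ell_{x,\rho}|\le C\beta(x,r)\qquad(r/2\le\rho\le r).\tag{2.3}$$

**Lemma 2.2** (uses only part (a)). *There is $\varepsilon_0\in(0,\frac12)$ such that, if $x\in B_2$, $r\le\varepsilon_0$ and $e(x,r)\le\varepsilon_0|\nabla\ell_{x,r}|$, then for $0<\rho\le r$,*
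$$\beta(x,\rho)\le(\rho/r)^{\alpha_0}e(x,r),\qquad|\nabla\ell_{x,\rho}-\nabla\ell_{x,r}|\le\tfrac12|\nabla\ell_{x,r}|.\tag{2.4}$$
*In particular $\mu(x,\rho)\le4C_0^2\mu(x,\rho')$ for all $\rho,\rho'\le r$.*

*Proof.* We claim that for some $\varepsilon_1>0$, the hypotheses with $\varepsilon_1$ in place of $\varepsilon_0$ imply $\beta(x,\rho)\le e(x,r)/2$ for $\rho\in[r/2,r]$. Otherwise take counterexamples with $\varepsilon_1\to0$, and set $\ell_i=\ell_{x_i,r_i}$ and $E_i=r_ie(x_i,r_i)$. Summing (2.3) over dyadic radii gives the growth bound for $v_i$. By (a), $\beta(x_i,\rho)/e(x_i,r_i)\to0$ along a subsequence, uniformly for $\rho\in[r_i/2,r_i]$. This is a contradiction.

The claim gives $e(x,r/2)=2^{-\alpha_0}e(x,r)$. When we iterate it, (2.3) shows that the slopes change in total by at most $Ce(x,r)\le C\varepsilon_0|\nabla\ell_{x,r}|$. If $C\varepsilon_0\le\frac12$ and $\varepsilon_0\le\varepsilon_1/2$, the iteration never stops, and (2.4) follows. The last assertion follows from (2.2). ∎

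**Lemma 2.3.** *For every $\varepsilon>0$ there is $K\ge1$ with the following property. Suppose $x\in B_2$, $Kr\le1$, $M\ge r^{\alpha_0/2}$, and*
$$\mu(y,\rho)\le M\quad(y\in B_{Kr}(x),\ r\le\rho\le Kr),\qquad\mu(x,\rho)\le M(\rho/r)^{\alpha_0/2}\quad(r\le\rho\le4).$$
*Then $e(x,r)\le\varepsilon M$.*

*Proof.* Take counterexamples with $K\to\infty$, and apply (b) with $\ell_i=u_i(x_i)$ and $E_i=M_ir_i$. Along a subsequence, $\beta(x_i,tr_i)/M_i\to0$ uniformly for $t$ in each interval $[1,T]$. For $t\ge T$ we have $t^{-\alpha_0}\beta(x_i,tr_i)\le C_0T^{-\alpha_0/2}M_i$. Also $r_i^{\alpha_0}/M_i\to0$. Thus $e(x_i,r_i)/M_i\to0$, a contradiction. ∎

**Proof of Theorem 1.1 for $\sigma>0$.** Normalize $\mathcal N=1$. Take $K$ from Lemma 2.3 for $\varepsilon=\varepsilon_0/(128C_0^3)$. Choose $0<\alpha\le\alpha_0/2$ with $(2K)^\alpha\le2$, and put $r_0=\min(\varepsilon_0,1/(2K))$. Let $M(r)=M_0r^\alpha$, where $M_0\ge1$ is so large that $\mu(x,\rho)\le M(\rho)$ for $x\in B_2$ and $r_0\le\rho\le4$.

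For $x\in B_2$, let $r(x)$ be the largest number $r=2^{-j}r_0$, $j\geq 1$, with $\mu(x,r)>M(r)$. Put $r(x)=0$ if there is none. Then
$$\mu(x,\rho)\le4M(\rho)\qquad(r(x)\le\rho\le4).\tag{2.5}$$

*Claim: if $r=r(x)>0$ and $\|x\|<1+Kr$, then $e(x,r)\le\varepsilon_0|\nabla\ell_{x,r}|$.*

We argue by induction, assuming the claim at all points with a larger stopping radius. Let $y\in B_{Kr}(x)$ and $r\le\rho\le Kr$. If $\rho\ge r(y)$, then $\mu(y,\rho)\le8M(r)$ by (2.5).

Otherwise $r(y)\ge2r$, so $\|y\|<1+Kr(y)$ and the claim holds at $y$. By Lemma 2.2, $\mu(y,\rho)\le4C_0^2\mu(y,\rho')$ for $\rho'=\min(r(y),Kr)$. If $\rho'=r(y)$, then $\mu(y,\rho')\le8M(r)$. If $\rho'=Kr$, then $\mu(y,\rho')\le2\mu(x,2Kr)\le16M(r)$.

So Lemma 2.3 applies with $M=64C_0^2M(r)$, and gives $e(x,r)\le\varepsilon_0M(r)/(2C_0)$. Since $\mu(x,r)>M(r)$, (2.2) gives $|\nabla\ell_{x,r}|\ge M(r)/(2C_0)$. This proves the claim.

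For $x\in B_1$ we now have $\beta(x,\rho)\le C\rho^\alpha$ for all $\rho\le4$. This follows from (2.5) if $\rho\ge r(x)$, and from the claim and (2.4) otherwise. By (2.3), $\ell_{x,\rho}$ converges as $\rho\to0$ to an affine function $\ell_x$ with $|\nabla\ell_x|\le C$ and $|u-\ell_x|\le C\rho^{1+\alpha}$ on $B_\rho(x)$. This is (1.1). ∎

## 3. The local equation

Let $s=1$, $\alpha_0=\frac12$ and $\mathcal A(\zeta)=|\zeta|^{p-2}\zeta$. We use the following standard facts.

* A solution bounded by $H$ in $B_2$ has Hölder norm and $\int|\nabla u|^p$ bounded in $B_1$ in terms of $H$ [CDG].
* Locally uniform limits of solutions are solutions. (Testing the difference of two equations with a cutoff times $u_i-u_k$ shows that the gradients are Cauchy.)
* The $L^1$ Poincaré inequality and Rellich's theorem hold, and $\int|\varphi|\le C|\{\varphi\ne0\}|^{1/Q}\int|\nabla\varphi|$ for compactly supported $\varphi$ [J, GN].

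### 3.1. The Liouville theorem

Let $U$ be a solution on all of $G$ such that, for some $a\in(0,1]$,
$$\operatorname*{osc}_{B_\rho(y)}U\le\rho^a\qquad(y\in G,\ \rho\ge1).\tag{3.1}$$
Then $U$ is uniformly continuous and $\sup_y\int_{B_1(y)}|\nabla U|^p<\infty$.

**Lemma 3.1.** *Suppose $z\in G$ satisfies $U(zxh)=U(xzh)$ for all $x,h$. Then*
$$U(zx)-U(x)\le\Theta:=\inf_{k\ge1}\frac{(1+\|z^k\|)^a}{k}\qquad\text{for all }x.$$

*Proof.* The left translate $U_z=U(z\,\cdot)$ is a solution satisfying the same bounds as $U$. The difference $w=U_z-U$ is uniformly continuous. It is bounded, because $w(x)=U(xz)-U(x)$. Moreover
$$\sum_{j=0}^{k-1}w(xz^j)=U(xz^k)-U(x)\le(1+\|z^k\|)^a .$$
Fix $\delta>0$. It follows that there is $D$ such that every ball $B_D(x)$ contains a point $y$ with $w(y)\le\Theta+\delta$. Choose $\varrho\in(0,1)$ such that $w$ oscillates by at most $\delta$ on balls of radius $\varrho$.

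For $0<\varepsilon<\min(\delta,1)$ and $t\ge\Theta+2\delta$, put
$$\varphi=(w-\varepsilon\|\cdot\|-t)_+,\qquad Z_t=\{\varphi>0\},\qquad\mathcal V(t)=|\{x:d(x,Z_t)<1\}|.$$
Then $\varphi$ has compact support and $\mathcal V(t)\le C\varepsilon^{-Q}$. Constants below may depend on $\delta$, but not on $\varepsilon$ or $t$. If $x\in Z_{t+3\delta}$ and $y\in B_D(x)$ is as above, then
$$\varphi\ge\delta,\ w\ge t+\delta\ \text{ on }B_\varrho(x),\qquad\varphi=0,\ w\le t\ \text{ on }B_\varrho(y).\tag{3.2}$$

We shall find a function $P\ge0$, a radius $D'$, and an exponent $\eta>0$ independent of $\delta$, such that for small $\varepsilon$,
$$\int_GP\le C\varepsilon^\eta\,\mathcal V(t),\qquad\int_{B_{D'}(x)}P\ge c\quad\text{for all }x\in Z_{t+3\delta}.\tag{3.3}$$
Granting this, $\int_{B_{D'+1}(x')}P\ge c$ whenever $d(x',Z_{t+3\delta})<1$. Integrating in $x'$ gives
$$\mathcal V(t+3\delta)\le C\varepsilon^\eta\,\mathcal V(t).$$
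Fix an integer $j>Q/\eta$ and let $t_j=\Theta+(3j+2)\delta$. Then $\mathcal V(t_j)\le C\varepsilon^{j\eta-Q}<|B_1|$ for small $\varepsilon$, so $Z_{t_j}$ is empty. Letting $\varepsilon\to0$ and then $\delta\to0$ proves the lemma.

To obtain (3.3), take
$$P=\mathbf 1_{Z_t}\,\big(\mathcal A(\nabla U_z)-\mathcal A(\nabla U)\big)\cdot\nabla w .$$
Test the difference of the two equations with $\varphi$. Since $\nabla\|\cdot\|$ is bounded,
$$\int P\le C\varepsilon\int_{Z_t}(|\nabla U|+|\nabla U_z|)^{p-1}\le C\varepsilon\,\mathcal V(t).$$
The last step uses Fubini's theorem and the energy bound on unit balls.

By (3.2) and Poincaré's inequality, $\int_{B_{D'}(x)}|\nabla\varphi|\ge c$ for a suitable $D'$. Hence $\int_{B_{D'}(x)\cap Z_t}|\nabla w|\ge c/2$ for small $\varepsilon$. On $Z_t$ we have $P\ge c(|\nabla U|+|\nabla U_z|)^{p-2}|\nabla w|^2$. For $p\ge2$ this is at least $c|\nabla w|^p$, and the second inequality in (3.3) follows. For $p<2$ it follows from the Cauchy–Schwarz inequality and $\int_{B_{D'}(x)}(|\nabla U|+|\nabla U_z|)^{2-p}\le C$. ∎

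**Corollary 3.2.** *$U$ is a Lipschitz function of $\bar x$ alone. If $a<1$, it is constant.*

*Proof.* The sets $N_j=\{x_1=\dots=x_j=0\}$ are normal subgroups, and $N_n=\{0\}$. The element $z=\exp(tX_j)$ is central modulo $N_j$, and $\|z^k\|=k^{1/d_j}\|z\|$. If $U$ is $N_j$-invariant, Lemma 3.1 therefore applies to $z$ and $z^{-1}$. When $d_j>a$ we have $\Theta=0$, so $U$ is $N_{j-1}$-invariant.

By descending induction, $U$ is $N_m$-invariant, and it is constant if $a<1$. If $a=1$, then, since $G/N_m$ is abelian, the lemma applies to $z=\exp(tX_j)$ for every $j\le m$, with $\Theta=\|z\|\le C|t|$. ∎

### 3.2. Proof of Proposition 2.1 for $s=1$

**(b)** A subsequence converges to an entire solution satisfying (3.1) with $a=1$. By Corollary 3.2 it is a globally Lipschitz $p$-harmonic function on $\mathbb R^m$. The Euclidean $C^{1,\alpha}$ estimate [Di], applied on balls of radius $R\to\infty$, shows that it is affine.

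**(a)** Assume $\Lambda_i=|\xi_i|\ge1$ and $\xi_i/\Lambda_i\to\omega$. Put
$$b_i(\zeta)=\Lambda_i^{2-p}\big(\mathcal A(\xi_i+\zeta)-\mathcal A(\xi_i)\big),\qquad\Phi_i(\zeta)=(1+|\zeta|/\Lambda_i)^{p-2}|\zeta|^2 .$$
Then $\int b_i(\nabla v_i)\cdot\nabla\varphi=0$ for test functions $\varphi$. Uniformly in $i$,
$$b_i(\zeta)\cdot\zeta\simeq|b_i(\zeta)||\zeta|\simeq\Phi_i(\zeta)\ge c|\zeta|^{p_-}-C.$$
Suppose $|\nabla\psi|\le L$ and $\varphi=(v_i-\psi)_+$ has compact support in some ball. The integrand $b_i(\nabla v_i)\cdot(\nabla v_i-\nabla\psi)$ is at least $c\Phi_i(\nabla v_i)-C_L$. Hence
$$\int_{\{\varphi>0\}}\Phi_i(\nabla v_i)\le C_L|\{\varphi>0\}|.\tag{3.4}$$
In particular, $\Phi_i(\nabla v_i)$ is bounded in $L^1_{\rm loc}$. Along a subsequence, $v_i\to v$ in $L^1_{\rm loc}$ and $\nabla v_i\rightharpoonup\nabla v$ in $L^{p_-}_{\rm loc}$.

We have $b_i(\zeta)\to\zeta+(p-2)(\omega\cdot\zeta)\omega$ locally uniformly. On compact sets, the integrals of $|b_i(\nabla v_i)|$ and $|\nabla v_i|$ over $\{|\nabla v_i|>T\}$ tend to zero as $T\to\infty$, uniformly in $i$. Therefore
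$$\sum_{j\le m}X_j^2v+(p-2)(\omega\cdot\nabla)^2v=0 .$$
This operator is a sum of squares in another basis of the first layer, so it is hypoelliptic [H]. Write $d(I)=\sum I_jd_j$ for a multi-index $I$. Interior estimates and dilation give $\sup_{B_R}|\partial^Iv|\le C_IR^{3/2-d(I)}$ for $R\geq1$. Hence $v$ is affine.

It remains to prove uniform convergence on each $B_R$. Use (3.4) in $B_{R+2}$ with $\psi=v+C(\|\cdot\|-R)_++t$, where $t\ge0$ and $C$ is large. The function $I_i(t)=\int\varphi$ satisfies
$$I_i\le C|\{\varphi>0\}|^{1+1/Q}=C(-I_i')^{1+1/Q}.$$
So it vanishes for $t\ge CI_i(0)^{1/(Q+1)}$. Since $I_i(0)\to0$, we get $\sup_{B_R}(v_i-v)_+\to0$. The same argument applies to $-v_i$. ∎

This proves Theorem 1.1 for $s=1$. From now on $s<1$ and $G$ is any homogeneous group.

## 4. Nonlocal estimates uniform in the slope

Let $\omega\in\mathbb R^m$ be a unit vector. If $\sigma>0$, let $\Lambda\in[0,\infty]$ and $\kappa=\min(sp,\sigma)=sp-(p-2)_+$. If $\sigma\le0$, we allow only $\Lambda=0$, and put $\kappa=sp$. Define
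$$b(h,t)=\frac{J(\Lambda\omega\cdot\bar h+t)-J(\Lambda\omega\cdot\bar h)}{(1+\Lambda)^{p-2}},\qquad W(\rho,t)=\Big(\frac{\Lambda\rho+t}{1+\Lambda}\Big)^{p-2},$$
and $\Phi(h,t)=W(|\omega\cdot\bar h|,|t|)\,t^2$. For $\Lambda=\infty$ take limits, so that $b=(p-1)|\omega\cdot\bar h|^{p-2}t$. All constants in this section are independent of $\Lambda$ and $\omega$. We have
$$b(h,t)t\simeq\Phi(h,t),\qquad\lambda^{p_-}\Phi(h,t)\le\Phi(h,\lambda t)\le\lambda^{p_+}\Phi(h,t)\quad(\lambda\ge1).\tag{4.1}$$

For $h$ uniformly distributed in $B_\rho$, the variable $\omega\cdot\bar h/\rho$ is bounded and has bounded density. Since $p-2>-1$, this gives
$$\rho^{-Q}\int_{B_\rho}\Phi(h,t)\,dh\le CW(\rho,t)t^2,\qquad\int_{B_\rho}\Phi(h,\|h\|)\,d\nu\le C\rho^{p-sp},\tag{4.2}$$
and, for each $\epsilon>0$,
$$\Phi(h,t)\ge c_\epsilon W(\rho,t)t^2\quad\text{for }h\in B_\rho\text{ outside a set of measure }\epsilon|B_\rho|.\tag{4.3}$$
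The base in the definition of $W$ lies between $\rho$ and $t$, and equals $t$ if $\Lambda=0$. So
$$\begin{aligned}\rho^{-sp}W(\rho,t)&\ge\rho^{-\kappa}t^{p_+-2}&&(\rho\le t\le1),\\ \rho^{-sp}W(\rho,t)\,t&\le\rho^{-\kappa}(t+t^{p-1})&&(\rho\ge1).\end{aligned}\tag{4.4}$$

Define $\mathcal L_R$ like $L_R$, with $b(h,\Delta_hv)$ in place of $J(\Delta_hv)$. Solutions are understood to be locally bounded and to have locally finite energy $\iint\Phi(h,\Delta_hv)\,d\nu\,dx$. Bounded, compactly supported functions of finite energy are admissible tests, since mollification by left translations commutes with $\Delta_h$. The integrands are symmetric under $(x,h)\mapsto(xh,h^{-1})$.

We use three identities. First, if $\nabla\ell=\Lambda\omega$, then $L_R(\ell+v)=(1+\Lambda)^{p-2}\mathcal L_Rv$. Second,
$$\mathcal L_\rho v=\mathcal L_{\rho'}v+T_{\rho,\rho'}v,\qquad T_{\rho,\rho'}v(x)=\int_{\rho\le\|h\|<\rho'}b(h,\Delta_hv(x))\,d\nu .$$
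Third, if $v'=v(x_0\delta_r\cdot)/E$ and $\mathcal L'$ has parameter $\Lambda'=r\Lambda/E$, then
$$\mathcal L'_{R/r}v'=\frac{r^{sp}}{E\,W(r,E)}\,(\mathcal L_Rv)(x_0\delta_r\cdot),\tag{4.5}$$
and $T$ scales in the same way.

**Lemma 4.1.** *There is $\gamma>0$ such that, if $\mathcal L_1v=f$ in $B_2$, $|v|\le H$ in $B_3$ and $\operatorname{osc}_{B_2}f\le H$, then*
$$\sup_{B_2}|f|+\int_{B_1}\int_{B_1}\Phi(h,\Delta_hv)\,d\nu\,dx+[v]_{C^\gamma(B_1)}\le C(H).$$

*Proof.* We use De Giorgi's method, with the treatment of tails from [Si].

*Step 1: energy.* If $\varphi=(v-\psi)_+$ at both $x$ and $xh$, then $\Delta_h\varphi$ lies between $0$ and $\Delta_hv-\Delta_h\psi$. Distinguishing whether $|\Delta_hv|\ge2|\Delta_h\psi|$, we get from (4.1)
$$b(h,\Delta_hv)\Delta_h\varphi\ge c\,\Phi(h,\Delta_h\varphi)+c\,|b(h,\Delta_hv)\Delta_h\varphi|-C\Phi(h,\Delta_h\psi).\tag{4.6}$$
The last term may be dropped if $\varphi$ vanishes at both points.

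Take $\psi$ Lipschitz, equal to $-H-1$ in $B_{3/2}$ and to $H$ outside $B_{7/4}$. By (4.6) and (4.2), $\int f\varphi\ge-C$, so $\sup f\ge-C$. Applying this also to $-v$, with $-\omega$, bounds $|f|$. The same test then bounds the energy.

*Step 2: decrease of the supremum.* We claim that for a small $\eta>0$ and all small $\gamma>0$ the following holds. Suppose $R\ge2$ and
$$|\mathcal L_Rv|\le\eta,\ \ |v|\le1\ \text{ in }B_1,\qquad|v(y)|\le2(4\|y\|)^\gamma-1\ \text{ in }B_{R+1}\setminus B_1 .\tag{4.7}$$
If $v\le0$ on at least half of $B_1$, then $v\le1-\eta$ in $B_{1/4}$.

Let $\psi=1-4\eta(1-2\|\cdot\|)_+$. For $t\ge0$, test with $\varphi=(v-\psi-t)_+\mathbf 1_{B_1}$. Let $Z_t=\{\varphi>0\}\subset B_{1/2}$ and $I(t)=\int\varphi$.

If $x\in Z_t$ and $xh\notin B_1$, then $\|h\|\ge\frac12$ and $\Delta_hv(x)\le4\eta+2((8\|h\|)^\gamma-1)$. By (4.2) and (4.4), these pairs contribute at least $-o(1)I(t)$ as $\eta,\gamma\to0$.

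For pairs in $B_1$ use (4.6). By (4.3), the pairs with $x\in Z_t$ and $v(xh)\le0$ contribute at least $cI(t)$ to its middle term. For small $\eta,\gamma$, this absorbs both the exterior pairs and the right-hand side. Thus
$$I(t)+\int_{Z_t}\int_{B_{1/2}}\Phi(h,\Delta_h\varphi)\,d\nu\,dx\le C\eta^{p_-}|Z_t|.\tag{4.8}$$
Since $I'=-|Z_t|$ and $I(0)\le C\eta$, we obtain
$$|Z_{\eta/2}|\le4\eta^{-1}I(\eta/4)\le C\exp(-c\eta^{1-p_-}).\tag{4.9}$$

For $\eta/2\le t<t'\le\eta$, choose $\rho<\frac12$ with $|B_\rho|=4|Z_t|$. If $x\in Z_{t'}$, then at least half of the points $h\in B_\rho$ satisfy both $xh\notin Z_t$ and $\Phi(h,1)\ge cW(\rho,1)$. So (4.8), (4.1) and (4.4) give
$$|Z_{t'}|\le C(t'-t)^{-p_+}|Z_t|^{1+\kappa/Q}.$$
De Giorgi's iteration gives $|Z_\eta|=0$, provided $|Z_{\eta/2}|\le c\eta^{p_+Q/\kappa}$. By (4.9) this holds for small $\eta$. Since $\psi\le1-2\eta$ in $B_{1/4}$, the claim follows.

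*Step 3: iteration.* Take $\gamma$ so small that also $4^{-\gamma}\ge1-\eta/2$ and $\gamma p_+\le\kappa$. If (4.7) holds, the claim applies to $v$ or to $-v$, say to $v$. By (4.4) and (4.5), the function $4^\gamma(v\circ\delta_{1/4}+1)-1$ again satisfies (4.7), with new $\Lambda$ and $R$. Hence $\operatorname{osc}_{B_{4^{-j}}}v\le2\cdot4^{-j\gamma}$. Finally, for $v$ as in the lemma and $x_0\in B_1$, the function $v(x_0\delta_r\cdot)/H$ satisfies (4.7) when $r=r(H)$ is small. ∎

**Lemma 4.2.** *If $\rho<\rho'\le2\rho$, $d(x,y)\le\rho$ and $\operatorname{osc}_{B_{3\rho}(x)}v\le H$, then*
$$|T_{\rho,\rho'}v(x)-T_{\rho,\rho'}v(y)|\le C\rho^{-sp}W(\rho,H)H\Big(\frac{d(x,y)}\rho+\frac{|v(x)-v(y)|}H\Big)^\theta .$$

*Proof.* By scaling, assume $\rho=H=1$. We may assume $\Lambda<\infty$, since the other case follows in the limit. Let $\lambda\le2$ be the expression in parentheses, and let $D(q,t)=J(q+t)-J(q)$. Then
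$$(1+\Lambda)^{p-2}T_{1,\rho'}v(x)=\int_{B_3(x)}D(q,t)\,k(x,z)\,dz,$$
where $q=\Lambda\omega\cdot(\bar z-\bar x)$, $t=v(z)-v(x)\in[-1,1]$, and $k$ is the truncated kernel, which is bounded.

Replacing $x$ by $y$ changes $q$ by at most $\mu:=C\Lambda\lambda$ and $t$ by at most $\lambda$. It changes $k$ by at most $C\lambda$ outside a set of measure $C\lambda$. If $\Lambda\le1$, the result follows from the local $\theta$-Hölder continuity of $J$.

Let $\Lambda>1$. We need the bound $C\Lambda^{p-2}\lambda^\theta$. As a function of $z$, the variable $q$ satisfies $|q|\le C\Lambda$ and has density at most $C/\Lambda$. Also $|D|\le C(1+|q|)^{p-2}$. Hence $\int|D|\le C\Lambda^{p-2}$, and the integral of $|D|$ over a set of measure $C\lambda$ is at most $C\Lambda^{p-2}\lambda^\theta$. This controls the change of $k$.

The change of $D$ is estimated in two regions.

* On $\{|q|\le2\mu+4\}$ it contributes at most $C\mu^\theta/\Lambda$ if $\mu\le1$, by Hölder continuity. If $\mu>1$, it contributes at most $C\mu^{p-1}/\Lambda$, by the bound on $|D|$.
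* On $\{|q|>2\mu+4\}$ it is at most $C|p-2||q|^{p-3}\mu+C|q|^{p-2}\lambda$. The integral is at most $C\Lambda^{p-2}\lambda$ if $p\ge2$, and at most $C\Lambda^{p-2}\lambda+C\mu^{p-1}/\Lambda$ if $p<2$.

Each of these quantities is at most $C\Lambda^{p-2}\lambda^\theta$. ∎

Blow-up limits may grow too fast for the full operator to be defined, so we work modulo constants. Call $v\in C(G)$ *entire* if, for every $R>0$, $f_R:=\mathcal L_Rv$ is a locally bounded function, and $\operatorname{osc}_Kf_R\to0$ as $R\to\infty$ for each compact $K$. Then $f_R$ is continuous and
$$f_R(x)-f_R(y)=\lim_{R'\to\infty}\big(T_{R,R'}v(x)-T_{R,R'}v(y)\big).\tag{4.10}$$
For $\sigma>0$ we fix $\alpha_0=\frac12\min(\kappa/p_+,\,d_*-1)$.

**Lemma 4.3.** *Let $a=1+\alpha_0$ if $\sigma>0$, and let $0<a<sp/(p-2)$ if $\sigma\le0$. Let $\mathcal L^i$ have parameters $\omega_i\to\omega$ and either $\Lambda_i\equiv0$ or $\Lambda_i\to\infty$. Suppose that $R_i\to\infty$, that $|v_i|\le C(1+\|\cdot\|)^a$ in $B_{4R_i}$, and that $\operatorname{osc}_K\mathcal L^i_{R_i}v_i\to0$ for each compact $K$. Then a subsequence converges locally uniformly to an entire function for the limiting operator.*

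*Proof.* For large $\rho$, Lemma 4.2 with $H=C\rho^a$ gives $\operatorname{osc}_KT_{\rho,\rho'}v_i\le C_K\rho^{-\kappa'}$. Here $\kappa'=\kappa-\alpha_0(p_+-1)$ if $\sigma>0$, and $\kappa'=sp-a(p-2)$ otherwise. In both cases $\kappa'>0$. Summing over dyadic annuli, and using (4.2) for the bounded ones, we get
$$\limsup_i\operatorname*{osc}_K\mathcal L_R^iv_i\le C_KR^{-\kappa'}\qquad(R\ge1).$$
By Lemma 4.1, the Hölder norms, the energies and the functions $\mathcal L^i_Rv_i$ are locally bounded. So $v_i\to v$ locally uniformly along a subsequence, and $v$ has locally finite energy by Fatou's lemma.

It remains to show that $\mathcal L^i_Rv_i\to\mathcal L_Rv$ in distributions. By (4.1), $|b(h,t)t'|\le\epsilon\Phi(h,t)+C_\epsilon\Phi(h,t')$. Thus, for a fixed test function, the region $\|h\|<\rho$ contributes at most $C\epsilon+C_\epsilon\rho^{p-sp}$, uniformly in $i$. On $\rho\le\|h\|<R$ the integrands converge almost everywhere. They are bounded there by $C(1+|\omega_i\cdot\bar h|^{p-2})$, which is uniformly integrable. Vitali's theorem finishes the proof. ∎

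## 5. Proof of Proposition 2.1 for $s<1$

Write $\xi_i=\Lambda_i\omega_i$. We have $r_i/E_i\le r_i^{-\alpha_0}$. On $B_1(x_i)$ we have $|\ell_i|\le A+CE_ir_i^{-1-\alpha_0}$, so $\Lambda_i\le Cr_i^{-\alpha_0}$. By (2.1) and scaling,
$$\operatorname*{osc}_K\mathcal L^i_{1/r_i}v_i\le C\,r_i^{sp}E_i^{1-p}(1+\Lambda_i)^{2-p}\big(r_i+E_i(1+\Lambda_i)\big)^\theta\le Cr_i^{\kappa-\alpha_0(p_+-1)}\to0.\tag{5.1}$$
By Lemma 4.3, a subsequence converges to an entire function. We must show that it is affine.

### 5.1. Case (a)

Here $\Lambda=\infty$ and the operator is linear. Let $v$ be entire with $|v|\le C(1+\|\cdot\|)^a$, where $0<a\le1+\alpha_0$. By (4.10) and Lemma 4.2, for $R\ge1$,
$$\operatorname*{osc}_{B_{2R}}f_R\le C\sum_{\rho=2^jR,\ j\ge0}\rho^{a-\sigma}(R/\rho)^{\theta\min(a,1)}\le CR^{a-\sigma}.$$
The series converges because $\sigma=\kappa+1-\theta$ and $\alpha_0<\kappa$. Lemma 4.1, applied to $R^{-a}v\circ\delta_R$, gives $[v]_{C^\gamma(B_R)}\le CR^{a-\gamma}$. If $a<\gamma$, then $v$ is constant.

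For fixed $g\in G$, the $j$-th coordinate of $x^{-1}gx$ is a polynomial in $x$ of weighted degree at most $d_j-1$. So $d(x,gx)\le C_g(1+\|x\|)^{1-1/d_n}$. Therefore, if $a\ge\gamma$, the entire function $v(g\,\cdot)-v$ satisfies the growth bound with the smaller positive exponent $a-\gamma/(2d_n)$.

Iterating, all left differences of $v$ of some fixed order $N$ vanish. Hence $Y_{j_1}\cdots Y_{j_N}v=0$ in distributions, for all indices. Each $\partial^I$ is a combination, with polynomial coefficients, of products of the $Y_j$ of weighted degree at least $d(I)$ [FS, Ch. 1]. So $v$ is a polynomial. Since $1+\alpha_0<d_*$, it is affine.

This proves (a), so **Lemma 2.2 is now available**.

### 5.2. The nonlocal counting argument

In this subsection $\sigma$ is arbitrary. Let $U$ be entire for $\Lambda=0$ and satisfy (3.1), where $a\le1$ and $\kappa_a:=sp-a(p-2)_+>0$. By (4.10) and Lemma 4.2,
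$$|f_R(x)-f_R(y)|\le CR^{-\kappa_a}\big(d(x,y)+|U(x)-U(y)|\big)^\theta\qquad(R\ge1,\ d(x,y)\le R).\tag{5.2}$$
By Lemma 4.1, $U$ is uniformly continuous, and $\int_{B_1(y)}\int_{B_R}|\Delta_hU|^p\,d\nu\,dx\le CR^p$ for all $y$ and $R\ge1$.

**Lemma 5.1.** *Lemma 3.1 and Corollary 3.2 hold for this $U$.*

*Proof.* Only (3.3) needs a new proof. In the notation used there, set $R=\varepsilon^{-1/(2p)}$ and
$$\Gamma(x,h)=\big(J(\Delta_hU_z)-J(\Delta_hU)\big)\Delta_h\varphi,\qquad P(x)=\int_{B_R}\Gamma_+\,d\nu .$$
By (4.10) and the hypothesis on $z$, $f_R(zx)=f_R(xz)$. So (5.2) gives $|L_RU_z-L_RU|\le CR^{-\kappa_a}$, and
$$\int_G\int_{B_R}\Gamma\,d\nu\,dx\le CR^{-\kappa_a}\mathcal V(t).$$
Where $\Gamma<0$, the increments $\Delta_hw$ and $\Delta_h\varphi$ have opposite signs. Both are then at most $\varepsilon\|h\|$ in absolute value, and $x$ or $xh$ lies in $Z_t$. So $\Gamma_-\le C\varepsilon(|\Delta_hU|^p+\|h\|^p)$ there. Hence
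$$\int P\le C(\varepsilon R^p+R^{-\kappa_a})\mathcal V(t)\le C\varepsilon^\eta\,\mathcal V(t),\qquad\eta=\kappa_a/(2p).$$
For pairs joining the two balls in (3.2), we have $\Delta_hw\le-\delta$, $\Delta_h\varphi\le-\delta$ and $|\Delta_hU|+\|h\|\le C$. So $\Gamma\ge c$ on these pairs. This gives the second inequality in (3.3). ∎

### 5.3. Case (b)

Let $\sigma>0$. By Lemma 5.1, the limit $U$ is a Lipschitz function of $\bar x$. Suppose it is not affine. Normalize it so that $U(0)=0$ and its Euclidean Lipschitz constant is exactly $1$.

*Step 1: a non-affine solution that attains its maximal slope at a regular point.*

Let $\mathcal F$ be the class of entire functions, for $\Lambda=0$, that are $1$-Lipschitz functions of $\bar x$ and vanish at $0$. It is invariant under $V\mapsto r^{-1}(V(x\delta_r\cdot)-V(x))$. By (5.2) and Lemma 4.3, it is compact under locally uniform convergence and lies in a single class $\mathcal S(A)$.

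On $\mathcal F$ the function $\beta$ is bounded. Hence
$$e_*(x,r)=\sup_{\rho\ge r}(r/\rho)^{\alpha_0}\beta(x,\rho)$$
is continuous in $(V,x,r)$. Apply Lemma 2.2 to $\lambda^{-1}(V(x\delta_\lambda\cdot)-V(x))$ at radius $r/\lambda$, and let $\lambda\to\infty$. This shows that (2.4) holds with $e_*$ in place of $e$ whenever $e_*(x,r)<\varepsilon_0|\nabla\ell_{x,r}|$, for any $x$ and $r$.

Choose points $x_i$ where $U$ is differentiable and $|\nabla U(x_i)|\to1$. The inequality $e_*(x_i,r)<\frac{\varepsilon_0}2|\nabla\ell_{x_i,r}|$ holds for small $r$. If it held for all $r$, then (2.4) with $r\to\infty$ would make $U$ affine. So equality holds at some $r_i$, and both sides are positive. By (2.4), $|\nabla\ell_{x_i,r_i}|\ge\frac23|\nabla U(x_i)|$. Moreover, the rescalings $V_i=r_i^{-1}(U(x_i\delta_{r_i}\cdot)-U(x_i))$ satisfy
$$|V_i(h)-\nabla U(x_i)\cdot\bar h|\le C\|h\|^{1+\alpha_0}\qquad(h\in B_1).$$
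A subsequential limit $V\in\mathcal F$ has $e_*(0,1)=\frac{\varepsilon_0}2|\nabla\ell_{0,1}|>0$, so it is not affine. By continuity, (2.4) applies at $(x,1)$ for all $x$ near $0$. Thus $V$ is $C^{1,\alpha_0}$ near $0$, and $\omega:=\nabla V(0)$ is a unit vector. The function $g=1-\omega\cdot\nabla V$ is nonnegative, and $g\le C\|\cdot\|^{\alpha_0}$ near $0$.

*Step 2: a strict inequality for translates.*

The set $\{g>0,\ V\ne0\}$ has positive measure. Otherwise $\nabla V=\omega\mathbf 1_{\{V\ne0\}}$ almost everywhere. Then $V$ is a nondecreasing function of $\omega\cdot\bar x$ with derivative $1$ at $0$. It vanishes only on a hyperplane, so $V=\omega\cdot\bar x$, which is false.

Choose a bounded set $\Sigma$ of positive measure on which $g\ge c$ and $|V|\ge c$. Fix $\varrho$ so small that $|V|\le c/2$ in $B_{2\varrho}$, and that $g\le\frac12$ on a Euclidean ball containing the projection of $B_{2\varrho}$. For small $\tau>0$, put
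$$z_\tau=\exp\Big(\tau\sum_{j\le m}\omega_jX_j\Big),\qquad V_\tau=V(z_\tau\cdot),\qquad w_\tau=1-\frac{V_\tau-V}\tau\in[0,2].$$
As $\tau\to0$, $w_\tau\to g$ in $L^1_{\rm loc}$ and uniformly near $0$.

For large $R$ let $F(x,t)=\int_{\varrho\le\|h\|<R}J(t-V(xh))\,d\nu$, so that $f_\varrho=f_R-F(\cdot,V)$. The following two estimates hold for $x\in B_\varrho$, small $\tau,\tau'$ and bounded $t$, uniformly in $R$. First,
$$F(z_\tau x,V(x)+\tau)-F(x,V(x))=\int\big[J(\tau w_\tau(xh)-\Delta_hV)-J(-\Delta_hV)\big]d\nu\ge c\tau\int_\Sigma w_\tau\ge c_1\tau .$$
Second,
$$|F(z_\tau x,t)-F(z_{\tau'}x,t)|\le C|\tau-\tau'| .$$
To see this, use $F(z_\tau x,t)=F(xz_\tau,t)$ and move the shift onto the kernel. The annulus of radius $\rho$ then contributes $C\rho^{-\sigma}|\tau-\tau'|$, and $\sigma>0$.

Now take $\tau'=V_\tau(x)-V(x)=\tau(1-w_\tau(x))$. The two estimates give
$$F(z_\tau x,V_\tau(x))-F(x,V(x))\ge c_1\tau(1-w_\tau(x))-C\tau w_\tau(x).$$
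Since $w_\tau$ is small near $0$, letting $R\to\infty$ gives a radius $\varrho'\le\varrho$ such that
$$L_\varrho V-L_\varrho V_\tau\ge c_1\tau/2\quad\text{in }B_{\varrho'},\text{ for all small }\tau.\tag{5.3}$$

*Step 3: contradiction.*

For small $\eta>0$ let $\psi=\eta(1-2\|\cdot\|/\varrho')$. Test (5.3) with $\varphi=(\psi-w_\tau-t)_+$, where $t\ge0$. The integrand is
$$\big(J(\Delta_hV)-J(\Delta_hV-\tau\Delta_hw_\tau)\big)\Delta_h\varphi .$$
Where it is positive, both $|\Delta_hw_\tau|$ and $|\Delta_h\varphi|$ are at most $|\Delta_h\psi|$. It is therefore at most
$$C\tau\eta^2\|h\|^2\big(|\Delta_hV|^{p-2}+\|h\|^{p-2}\big).$$
For $x\in B_{\varrho'}$, the $\nu$-integral of this over $B_\varrho$ is at most $C\tau\eta^2$. When $p<2$ we use here that $\omega\cdot\nabla V\ge\frac12$, which gives $\int_{B_\rho}|\Delta_hV(x)|^{p-2}dh\le C\rho^{Q+p-2}$ for $\rho\le\varrho$.

Thus $I(t)=\int\varphi$ satisfies $I\le C\eta^2|\{\varphi>0\}|=-C\eta^2I'$. So $I(\eta/2)\le Ce^{-c/\eta}$, uniformly in $\tau$. Letting $\tau\to0$,
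$$\int(\psi-g-\eta/2)_+\le Ce^{-c/\eta}.$$
But the integrand is at least $\eta/4$ on a ball of radius $c\eta^{1/\alpha_0}$. This is impossible for small $\eta$.

Hence $U$ is affine. This completes the proof of Proposition 2.1, and of Theorem 1.1 for $\sigma>0$. ∎

## 6. The range $\sigma\le0$

Now $p>2$ and $sp\le p-2$. The linearized operator no longer has positive order. Regularity comes instead from its zeroth-order term, which is strictly positive for a nonconstant solution. Normalize $\mathcal N=1$, and fix
$$\frac{sp}{p-1}<a<\frac{sp}{p-2}\le1 .$$

### Step 1: $u\in C^a$

There is $K$ with the following property. Suppose $x\in B_2$, $Kr\le1$, $M\ge1$, and $\operatorname{osc}_{B_\rho(y)}u\le M\rho^a$ for $y\in B_{Kr}(x)$ and $r\le\rho\le4$. Then $\operatorname{osc}_{B_r(x)}u\le M(r/2)^a$.

Indeed, rescale a sequence of counterexamples with $\ell_i=u_i(x_i)$ and $E_i=M_ir_i^a$. The middle expression in (5.1) is then $O(r_i^{sp-a(p-2)})$. By Lemma 4.3 there is an entire limit satisfying (3.1). By Lemma 5.1 it is constant, a contradiction.

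Let $r_j=2^{-j}/(2K)$ and $M=2r_0^{-a}$. By induction, $\operatorname{osc}_{B_\rho(y)}u\le M\rho^a$ for $\|y\|<1+2Kr_j$ and $r_j\le\rho\le4$. Thus $[u]_{C^a(B_1)}\le C$. By scaling and covering, $[u]_{C^a(B_9)}\le C$.

Since $a(p-1)>sp$, the equation now holds pointwise in $B_8$, with an absolutely convergent integral. Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Write the equation as
$$N_\varrho(x)+F_\varrho(x,u(x))=0,\tag{6.1}$$
where
$$N_\varrho(x)=\int\chi(\|h\|/\varrho)J(-\Delta_hu(x))\,d\nu,\qquad F_\varrho(x,t)=\int\frac{1-\chi(d(x,y)/\varrho)}{d(x,y)^{Q+sp}}J(t-u(y))\,dy .$$
The function $F_\varrho$ is smooth in $x$.

From now on, constants may depend on a lower bound for $\operatorname{osc}_{B_1}u$. By the Hölder bound, for every $t$ there is a ball of fixed radius in $B_2$ on which $|u-t|\ge\frac14\operatorname{osc}_{B_1}u$. So there are $c_0>0$ and $\varrho_0\in(0,\frac12]$ such that
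$$\partial_tF_\varrho\ge c_0,\qquad|Y_kF_\varrho|\le C\varrho^{-sp-d_n}\qquad(x\in B_8,\ |t|\le1,\ \varrho\le\varrho_0,\ k\le n).\tag{6.2}$$

Fix $k\le n$. For small $\tau$ put $z=\exp(\tau X_k)$ and $u^\tau=u(z\,\cdot)$.

### Step 2: $u$ is Lipschitz

Let $w=u^\tau-u$, $q=a(p-2)+1-sp\in(0,1)$ and $N=(sp+d_n)/q$. Suppose $(7-\|\cdot\|)^Nw$ has a positive maximum over $\overline B_7$ at $x$, and put $D=7-\|x\|$. For $\|h\|\le D/2$, maximality gives $\Delta_hw(x)\le Cw(x)\|h\|/D$.

The increments of $u$ and $u^\tau$ are $O(\|h\|^a)$. So for $\varrho\le\min(\varrho_0,D/2)$,
$$N_\varrho(zx)-N_\varrho(x)\ge-\frac{Cw(x)}D\int_{B_\varrho}\|h\|^{a(p-2)+1}d\nu\ge-\frac{Cw(x)\varrho^q}D .$$
Subtract (6.1) at $x$ from (6.1) at $zx$, and use (6.2):
$$c_0w(x)\le Cw(x)\varrho^q/D+C|\tau|\varrho^{-sp-d_n}.$$
Choosing $\varrho=cD^{1/q}$ with $c$ small gives $D^Nw(x)\le C|\tau|$. The same argument applies to $-u$. So $|u^\tau-u|\le C|\tau|$ in $B_6$ for every $k$. Hence $u$ is Lipschitz in $B_5$ for the Euclidean metric, and therefore also for $d$.

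### Step 3: the derivatives are Hölder continuous

Now put $w=(u^\tau-u)/\tau$, $u_\lambda=(1-\lambda)u+\lambda u^\tau$ and $\vartheta=\frac12\min(1,p-2)$. The difference quotient of (6.1), with $\varrho=\varrho_0$, reads
$$\int\mathcal K(x,y)(w(x)-w(y))\,dy+c(x)w(x)=f(x)\qquad(x\in B_3),\tag{6.3}$$
where
$$\mathcal K(x,y)=\frac{\chi(d(x,y)/\varrho_0)}{d(x,y)^{Q+sp}}\int_0^1J'(u_\lambda(x)-u_\lambda(y))\,d\lambda,$$
$$c(x)=\int_0^1\partial_tF_{\varrho_0}(x,u_\lambda(x))\,d\lambda\ge c_0,\qquad f(x)=\frac{F_{\varrho_0}(x,u^\tau(x))-F_{\varrho_0}(zx,u^\tau(x))}\tau .$$
By Step 2, $w$ is bounded, and $c$ and $f$ are bounded in $C^\vartheta$. All bounds here and below are uniform in $\tau$.

Fix $x_0\in B_2$. Let $r_j=4^{-j}$ and $B^j=B_{r_j}(x_0)$, and set
$$O_j=\operatorname*{osc}_{B^j}w,\qquad\mu_j=r_j^{-1}\max_{\lambda=0,1}\operatorname*{osc}_{B^j}u_\lambda\le C,\qquad m_j=r_j^{-\sigma}\mu_j^\vartheta,$$
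$$D_j=c_0+\inf_{d(x_0,x)\le2r_j}\int_{G\setminus B^{j-1}}\mathcal K(x,y)\,dy .$$
We claim that for $j\ge1$,
$$D_jO_j\le Cr_j^\vartheta+C\sum_{0\le i<j}(r_j/r_i)^\vartheta m_iO_i .\tag{6.4}$$

Let $\psi=O_{j-1}(d(x_0,\cdot)/r_j-1)_+$. On $\overline{B^{j-1}}$, the maximum of $w-\psi$ and the minimum of $w+\psi$ are attained at points $x_1,x_2$ within distance $2r_j$ of $x_0$. We have $w(x_1)-w(x_2)\ge O_j$. For $y\in B^{j-1}$,
$$w(x_1)-w(y)\ge-O_{j-1}\frac{d(x_1,y)}{r_j},\qquad w(x_2)-w(y)\le O_{j-1}\frac{d(x_2,y)}{r_j}.$$
Subtracting (6.3) at $x_2$ from (6.3) at $x_1$ therefore gives
$$\begin{aligned}D_jO_j\le Cr_j^\vartheta&+\frac{O_{j-1}}{r_j}\sum_{l=1,2}\int_{B^{j-1}}\mathcal K(x_l,y)\,d(x_l,y)\,dy\\&+\int_{G\setminus B^{j-1}}|\mathcal K(x_1,y)-\mathcal K(x_2,y)|\,|w(x_2)-w(y)|\,dy .\end{aligned}$$
For $x,y\in B^i$ and $d=d(x,y)$, we have $\mathcal K\le Cd^{-Q-\sigma}\min(1,\mu_ir_i/d)^{p-2}$. So the middle term is at most $Cm_{j-1}O_{j-1}$. For $y\in B^i\setminus B^{i+1}$ with $i\le j-2$, this bound and the local Hölder continuity of $J'$ give
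$$|\mathcal K(x_1,y)-\mathcal K(x_2,y)|\le Cr_i^{-Q-\sigma}\min\{\mu_i,\,r_j/r_i\}^{2\vartheta}\le Cr_i^{-Q}m_i(r_j/r_i)^\vartheta .$$
Both kernels vanish outside $B^0$. This proves (6.4).

Next we show that *for each $\epsilon>0$, the inequality $m_j/D_j\le C\epsilon^\vartheta$ holds for all but $C_\epsilon$ indices $j$.*

If $\sigma<0$, this is clear, since $m_j\le Cr_j^{-\sigma}$ and $D_j\ge c_0$. Let $\sigma=0$, and suppose $\mu_i\ge\epsilon$ and $r_i\le\varrho_0/8$. By the Lipschitz bound, the annulus $\{c\epsilon r_i\le d(x_0,\cdot)\le2r_i\}$ contains a ball of radius $c\epsilon r_i$ on which $|u_\lambda-u_\lambda(x_0)|\ge\epsilon r_i/4$, for $\lambda=0$ or for $\lambda=1$. Recall that
$$\int_0^1|(1-\lambda)t+\lambda t'|^{p-2}d\lambda\ge c\max(|t|,|t'|)^{p-2}.$$
So this ball contributes at least $c_\epsilon$ to $D_j$ once $j\ge i+C_\epsilon$. The balls obtained for different $i$ have overlap at most $C_\epsilon$. Hence
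$$D_j\ge c_\epsilon\,\#\{i\le j:\mu_i\ge\epsilon\}-C_\epsilon .$$
Thus, with boundedly many exceptions, either $\mu_j<\epsilon$ or $D_j>1/\epsilon$. This proves the assertion.

Finally, let $S_j=1+\sum_{i<j}m_iO_ir_i^{-\vartheta}$. By (6.4),
$$O_j\le Cr_j^\vartheta S_j/D_j,\qquad S_{j+1}\le(1+Cm_j/D_j)S_j .$$
Taking $\epsilon$ small gives $S_j\le Cr_j^{-\vartheta/2}$, and so $O_j\le Cr_j^{\vartheta/2}$.

Letting $\tau\to0$, we find that every $Y_ku$ is $\vartheta/2$-Hölder in $B_2$. So is every $X_ku$, $k\le n$, since $X_k$ is a combination of the $Y_l$ with polynomial coefficients. For $x\in B_1$ and small $h$,
$$u(xh)-u(x)=\int_0^1\sum_{k\le n}h_k\,X_ku(x\cdot(th))\,dt,\qquad|h_k|\le C\|h\|^{d_k}.$$
This gives (1.1) with $\alpha=\min(\vartheta/2,\,d_*-1)$. For the remaining $h\in B_1$, (1.1) follows from the bounds on $u$ and $\nabla u$. The proof of Theorem 1.1 is complete. ∎
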